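\documentclass[11pt,a4paper,twoside]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Len}{\mathcal{L}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Id}{Id}

\title{Topology of horospheres on nonpositively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the closure of horospheres on rank $1$ nonpositively curved manifolds, with no finiteness assumption. On a surface, a horocycle accumulates on all the vectors pointing to the limit set exactly when its geodesic ray is not almost minimizing. In higher dimension the same is true up to a phase, which is governed by the length spectrum. This phase cannot be removed: in every dimension $n\ge 3$ we construct a convex cocompact manifold, with curvature arbitrarily close to $-1$, whose closed geodesics all have integer length. Thus the length spectrum of a nonelementary negatively curved manifold can be arithmetic.
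\end{abstract}

Key words: horocyclic flow, horospheres, nonpositive curvature, orbit closures, length spectrum

\section{Introduction}

Let $M=X/\Gamma$ be a complete connected Riemannian manifold with nonpositive curvature, where $X$ is the universal cover. Let $\Lambda\subset\partial X$ be the limit set of $\Gamma$, and let $\Omega^+\subset T^1M$ be the set of vectors whose lifts point to $\Lambda$. This article is about the closures in $T^1M$ of the stable horospheres $H(v)$ of the geodesic flow $g_t$. On an oriented surface, these are the orbits of the horocyclic flow $h_s$. The definitions are given in Section \ref{Sec:preliminaries}.

In \cite{Bur23}, Burniol Clotet classified the closures of horocycles on nonelementary surfaces with finitely generated fundamental group. Depending on how the ray $g_{\R_+}v$ behaves with respect to the ends of the surface, either $h_\R v$ is closed or its closure is $h_\R v\cup\Omega^+$. We remove the finiteness hypothesis from this theorem, and we determine what remains of it in higher dimension.

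A geodesic ray $c:\R_+\to M$ is \emph{almost minimizing} if $t-d(c(0),c(t))$ is bounded. This notion replaces the classification of the ends.

\begin{theorem}\label{thm_surfaces}
Let $M$ be a complete orientable surface with nonpositive curvature, whose fundamental group is nonabelian and not necessarily finitely generated. For $v\in T^1M$,
\begin{enumerate}
\item if the ray $g_{\R_+}v$ is not almost minimizing, then $\overline{h_\R v}=h_\R v\cup\Omega^+$,
\item if the ray $g_{\R_+}v$ is almost minimizing, then $\overline{h_\R v}$ is the union of $h_\R v$ and a closed nowhere dense subset of $\Omega^+$.
\end{enumerate}
Moreover, $h_\R v$ is closed if and only if the horoballs of the lifts of $v$ form a locally finite family in $X$.
\end{theorem}

Item 1 contains the two cases of \cite[Theorem 1.1]{Bur23} in which the horocycle is not closed (Remark \ref{rem_finite}). Results of this kind go back to Hedlund \cite{Hed36} for hyperbolic surfaces, to Eberlein \cite{Ebe72,Ebe73} for a class of manifolds on which every vector is nonwandering, and to Dal'bo \cite{Dal00} in negative curvature. Link, Peign\'e and Picaud \cite{LPP06} proved the existence of a dense horocycle in $\Omega^+$ on nonpositively curved surfaces. We do not describe the nowhere dense set of item 2. It can be very irregular even on hyperbolic surfaces \cite{FLM24,DFLM25}; see \cite{Gar23} for variable negative curvature.

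We now allow any dimension. An isometry of $X$ has \emph{rank $1$} if it translates a geodesic that does not bound a flat half-plane. We say that $M$ is a \emph{nonelementary rank $1$ manifold} if $\Gamma$ contains two rank $1$ isometries with no common fixed point in $\partial X$. Let $\Len$ be the closed subgroup of $\R$ generated by the translation lengths of the rank $1$ elements of $\Gamma$. The length spectrum is called \emph{arithmetic} if $\Len\ne\R$.

\begin{theorem}\label{thm_general}
Let $M$ be a nonelementary rank $1$ manifold. Let $v_0\in T^1M$ have a lift tangent to an axis of a rank $1$ element of $\Gamma$, and put $\Omega_t=\overline{H(g_tv_0)}$. The union of the sets $\Omega_t$ is $\Omega^+$. Two of them, $\Omega_t$ and $\Omega_{t'}$, are equal if $t-t'\in\Len$ and disjoint otherwise. For $v\in T^1M$,
\begin{enumerate}
\item if the ray $g_{\R_+}v$ is not almost minimizing, then $\overline{H(v)}$ contains some $\Omega_t$, and it is equal to it when $v\in\Omega^+$,
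\item if the ray $g_{\R_+}v$ is almost minimizing, then $\overline{H(v)}\cap\Omega_t$ is nowhere dense in $\Omega_t$ for every $t$.
\end{enumerate}
\end{theorem}

In negative curvature, Dal'bo \cite{Dal00} showed that the condition $\Len=\R$ is equivalent to the existence of a dense horosphere in $\Omega^+$, and also to the topological mixing of the geodesic flow on its nonwandering set. Our proof of Theorem \ref{thm_general} follows her approach, through the action of $\Gamma$ on the space of horospheres.

One would like to have $\Omega_t=\Omega^+$ in all cases, as on surfaces. This is the well-known question of whether the length spectrum is always nonarithmetic. In negative curvature, the answer is positive for surfaces \cite{Dal99}, for locally symmetric spaces \cite{Kim06}, and when $\Gamma$ has a parabolic element or $\Lambda$ is not totally disconnected (see \cite{Dal00}). In general, nonarithmeticity is taken as a hypothesis in the theorems on mixing and counting, for instance in \cite{Rob03,PPS15,LL26}. Our main result is that it can fail.

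\begin{theorem}\label{thm_example}
For every $n\ge3$ and $\varepsilon>0$, there is a smooth complete convex cocompact $n$-manifold $M$, with sectional curvature in $[-1-\varepsilon,-1+\varepsilon]$ and fundamental group free of rank two, whose closed geodesics all have integer length. More precisely, $M$ has the marked length spectrum of the graph formed by two vertices joined by three edges of the same integer length.
\end{theorem}

\begin{corollary}\label{cor_example}
On this manifold, no ray $g_{\R_+}v$ with $v\in\Omega^+$ is almost minimizing, and yet no horosphere of $\Omega^+$ is dense in $\Omega^+$. The closures of these horospheres form a circle of pairwise disjoint sets. The geodesic flow is not topologically mixing on its nonwandering set.
\end{corollary}

By the results quoted above, one can take neither $n=2$ nor $\varepsilon=0$. For $n=3$, the metric is a compactly supported conformal perturbation of a hyperbolic Schottky manifold. We arrange that all the closed geodesics are gradient lines of finitely many locally defined functions with gradient of norm one, so that their lengths are sums of fixed constants. The construction uses cutoff functions, and we do not know whether real analytic examples exist.

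Finally, we return to surfaces. The geodesic $c_{\tilde v}$ of a lift $\tilde v$ of $v$ bounds two closed half-planes $X^\pm_{\tilde v}$, which contain the base points of $h_{\R_\pm}\tilde v$. Fix $o\in X$, and let $b_{\tilde v}$ be the Busemann function of $\tilde v$. We say that $v$ is \emph{positively} (resp.\ \emph{negatively}) \emph{horocyclic} if there are points $y_n\in\Gamma o$ in $X^+_{\tilde v}$ (resp.\ $X^-_{\tilde v}$) such that $b_{\tilde v}(y_n)\to-\infty$ and $d(y_n,c_{\tilde v})\to+\infty$. Let $\omega_\pm(v)$ be the set of accumulation points of $h_sv$ as $s\to\pm\infty$.

\begin{theorem}\label{thm_half}
Let $M$ be as in Theorem \ref{thm_surfaces} and let $v\in T^1M$. Then $\omega_+(v)=\Omega^+$ (resp.\ $\omega_-(v)=\Omega^+$) if and only if $v$ is positively (resp.\ negatively) horocyclic. At least one of the two equalities holds if $g_{\R_+}v$ is not almost minimizing. The nonwandering set of $h_s$ consists of $\Omega^+$ and the $h_s$-periodic vectors.
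\end{theorem}

The criterion is due to Schapira for hyperbolic surfaces \cite{Sch11a,Sch11b}. For finitely generated $\Gamma$, half-horocycles and the nonwandering set are described in \cite{Bur23}.

\section{Preliminaries}\label{Sec:preliminaries}

\subsection{Boundary at infinity and horospheres}

We give $\overline X=X\cup\partial X$ the cone topology and we fix $o\in X$, so that $\Lambda=\overline{\Gamma o}\cap\partial X$. For $v\in T^1X$, we write $\pi(v)$ for the base point, $c_v$ for the geodesic of $v$, and $v_+=c_v(+\infty)$.

A \emph{Busemann function} with \emph{center} $\xi\in\partial X$ is a function of the form
$$b(x)=t+\lim_{z\to\xi}\big(d(z,x)-d(z,o)\big),\qquad t\in\R.$$
It is convex and of class $C^2$, and $-\nabla b(x)$ is the unit vector at $x$ that points to $\xi$ \cite{HI77}. Let $\B$ be the space of Busemann functions, with the topology of uniform convergence on compact sets. The map $b\mapsto(\xi,b(o))$ is a homeomorphism from $\B$ to $\partial X\times\R$. The group $\Gamma$ acts on $\B$ by $\gamma b=b\circ\gamma^{-1}$, and this action commutes with the addition of constants.

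For $v\in T^1X$, let $b_v$ be the Busemann function with center $v_+$ that vanishes at $\pi(v)$. Note that $b_{g_tv}=b_v+t$. The \emph{horoball} of $v$ is $\{b_v\le0\}$, and the \emph{stable horosphere} of $v$ is $H(v)=\{w\in T^1X:b_w=b_v\}$. The stable horospheres of $T^1M$ are the projections of these sets.

The map $v\mapsto b_v$ is continuous and equivariant. It is also open, since for each $x\in X$ it has the continuous section $b\mapsto g_{b(x)}(-\nabla b(x))$, and these sections cover $T^1X$. Hence, for $v,w\in T^1M$ with lifts $\tilde v,\tilde w$,
\begin{equation}\label{eq_duality}
w\in\overline{H(v)}\iff b_{\tilde w}\in\overline{\Gamma b_{\tilde v}}.
\end{equation}
We say that $b\in\B$ is \emph{horospherical} if it is not bounded below on $\Gamma o$.

\begin{lemma}\label{lem_minimizing}
The ray $g_{\R_+}v$ is not almost minimizing if and only if $b_{\tilde v}$ is horospherical.
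\end{lemma}

\begin{proof}
Both conditions are independent of $o$, so we take $o=\pi(\tilde v)$. The quantity $t-d(\gamma o,c_{\tilde v}(t))$ is nondecreasing in $t$ and tends to $-b_{\tilde v}(\gamma o)$. Taking the supremum over $t\ge 0$ and $\gamma\in\Gamma$, we get $\sup_t\big(t-d_M(\pi(v),\pi(g_tv))\big)=-\inf_{\Gamma o}b_{\tilde v}$.
\end{proof}

\subsection{Rank 1 isometries}

If $\gamma$ has rank $1$, we denote its translation length by $l(\gamma)$, and the attracting and repelling end points of its axes by $\gamma^+$ and $\gamma^-$.

\begin{proposition}\label{prop_ballmann}\cite[Lemmas III.3.1--III.3.3]{Bal95}
Let $c$ be a geodesic of $X$ that does not bound a flat half-plane, and let $\gamma$ be a rank $1$ isometry.
\begin{enumerate}
\item There are $R>0$ and neighborhoods $U^\pm$ of $c(\pm\infty)$ such that every point of $U^-$ is joined to every point of $U^+$ by a geodesic. Any such geodesic meets the ball $B(c(0),R)$ and does not bound a flat half-plane.
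\item If isometries $\alpha_n$ satisfy $\alpha_n^{\pm1}o\to c(\pm\infty)$, then $\alpha_n$ has rank $1$ for large $n$, and $\alpha_n^\pm\to c(\pm\infty)$.
\item As $k\to+\infty$, $\gamma^k$ converges to $\gamma^+$ uniformly on compact subsets of $\overline X\setminus\{\gamma^-\}$. Every other point of $\partial X$ is joined to $\gamma^-$ by a geodesic that does not bound a flat half-plane.
\end{enumerate}
\end{proposition}

If $M$ is a nonelementary rank $1$ manifold, item 3 shows that all the $\Gamma$-orbits in $\partial X$ are infinite. Moreover, $\Lambda$ is perfect and $\Gamma$ acts minimally on it \cite[Theorem 1.1]{Ham09}.

\subsection{Gromov product}

We use the Gromov product in the following form. For $b,b'\in\B$, put
$$[b,b']=\inf_X\,(b+b')\in[-\infty,+\infty).$$
This quantity is $\Gamma$-invariant, and $[b+t,b']=[b,b']+t$. If a geodesic joins the two centers, the gradient of the convex function $b+b'$ vanishes along it, so the infimum is attained at each of its points. If this geodesic does not bound a flat half-plane, then $[\cdot,\cdot]$ is finite and continuous near $(b,b')$. Indeed, by item 1 of Proposition \ref{prop_ballmann}, the infimum for all nearby pairs is attained in a fixed ball.

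Given a rank $1$ isometry $\gamma$, we always denote by $b^+$ and $b^-$ Busemann functions with centers $\gamma^+$ and $\gamma^-$ such that $[b^+,b^-]=0$. They satisfy
\begin{equation}\label{eq_shift}
\gamma b^+=b^++l(\gamma),\qquad\gamma b^-=b^--l(\gamma).
\end{equation}
In particular, $b^+$ is horospherical if $\gamma\in\Gamma$. The function $[\cdot,b^-]$ is finite and continuous on the set of Busemann functions with center different from $\gamma^-$.

The next lemma is a version of the relation between cross-ratios and lengths \cite{Ota92,Dal00}.

\begin{lemma}\label{lem_lengths}
Let $\gamma\in\Gamma$ have rank $1$, and let $\alpha\in\Gamma$ satisfy $\alpha\gamma^+\ne\gamma^-$. Then $[\alpha b^+,b^-]\in\Len$.
\end{lemma}

\begin{proof}
Put $\alpha_n=\alpha\gamma^n$. We have $\alpha_no\to\alpha\gamma^+$ and $\alpha_n^{-1}o\to\gamma^-$. By Proposition \ref{prop_ballmann}, $\alpha_n$ has rank $1$ for large $n$, and $\alpha_n^+\to\alpha\gamma^+$. Choose $a_n\in\B$ with center $\alpha_n^+$ such that $a_n\to\alpha b^+$. The equality $\alpha_na_n=a_n+l(\alpha_n)$ can be written as $\gamma^na_n=\alpha^{-1}a_n+l(\alpha_n)$. Pairing with $b^-$ and using \eqref{eq_shift}, we obtain
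$$l(\alpha_n)-nl(\gamma)=[a_n,b^-]-[\alpha^{-1}a_n,b^-].$$
The left side is in $\Len$, and the right side tends to $[\alpha b^+,b^-]$.
\end{proof}

\subsection{Surfaces}

In this subsection, $M$ is as in Theorem \ref{thm_surfaces}. The boundary $\partial X$ is a circle on which $\Gamma$ preserves the orientation. The level sets of Busemann functions are properly embedded lines. Orienting them as in \cite[Section 2.1]{Bur23} and moving along them at unit speed, we obtain the continuous flow $h_s$.

This flow is proper on $T^1X$: if $v_n$ converges and $|s_n|\to\infty$, then $h_{s_n}v_n$ leaves every compact set. To see this, note that $(b,s)\mapsto h_sg_{b(o)}(-\nabla b(o))$ is a continuous bijection from $\B\times\R$ to $T^1X$, hence a homeomorphism by invariance of domain.

\begin{lemma}\label{lem_stabilizer}
If $\Gamma'$ is a free subgroup of $\Gamma$, the stabilizer in $\Gamma'$ of a point $\xi\in\partial X$ is cyclic.
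\end{lemma}

\begin{proof}
Let $b\in\B$ have center $\xi$. The map $\gamma\mapsto\gamma b-b$ is a homomorphism from the stabilizer to $\R$. Its kernel acts freely on the line $\{b=0\}$, preserving the orientation and the arc length, so it is abelian. The stabilizer is thus a solvable subgroup of a free group.
\end{proof}

The group $\Gamma$ contains a free subgroup $\Gamma'$ of rank two, so $X$ is not flat. The limit set $\Lambda'$ of $\Gamma'$ is infinite by Lemma \ref{lem_stabilizer}. On the geometrically finite surface $X/\Gamma'$, the pairs $(\gamma^-,\gamma^+)$ given by the rank $1$ elements are dense in $\Lambda'\times\Lambda'$ \cite[Corollaire 1.20]{LPP06}. Therefore $M$ is a nonelementary rank $1$ manifold.

The following fact is known \cite{Dal99,LPP06}. We include the short proof, because it shows where the dimension is used.

\begin{proposition}\label{prop_nonarith}
For a surface, $\Len=\R$.
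\end{proposition}

\begin{proof}
Take two rank $1$ elements of $\Gamma$ with no common fixed point. Call the first one $\gamma$, and let $\alpha$ be a large power of the second, so that $\alpha\gamma^\pm\notin\{\gamma^+,\gamma^-\}$. The centers $\xi_n^\pm$ of $a_n^\pm=\gamma^{\pm n}\alpha b^\pm$ tend to $\gamma^\pm$ and are different from $\gamma^\pm$. By Lemma \ref{lem_lengths}, for large $n$ the number
$$\Delta_n=[b^+,b^-]+[a_n^+,a_n^-]-[a_n^+,b^-]-[b^+,a_n^-]$$
belongs to $\Len$. It does not change if we add constants to $a_n^\pm$, so $\Delta_n\to0$ by continuity.

For large $n$, the pairs $\{\gamma^+,\xi_n^+\}$ and $\{\gamma^-,\xi_n^-\}$ lie in disjoint arcs of the circle. Hence either geodesics $(\gamma^-,\gamma^+)$ and $(\xi_n^-,\xi_n^+)$ cross, or geodesics $(\gamma^-,\xi_n^+)$ and $(\xi_n^-,\gamma^+)$ cross. In the first case, let $x$ be the crossing point. The first two infima in $\Delta_n$ are attained at $x$. The last two are not, because the gradients of $a_n^++b^-$ and $b^++a_n^-$ do not vanish at $x$. So $\Delta_n>0$. In the second case, $\Delta_n<0$ for the same reason. Thus $\Len$ is not discrete.
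\end{proof}

Recall that the Tits distance on $\partial X$ is the length metric of the angular distance $\angle(\xi,\eta)=\sup_x\angle_x(\xi,\eta)$. Two points at Tits distance greater than $\pi$ are joined by a geodesic of $X$ \cite[Proposition II.9.21]{BH99}.

\begin{lemma}\label{lem_gap}
Let $I$ be a connected component of $\partial X\setminus\Lambda$, and let $\gamma\in\Gamma$ preserve $I$. Then $\gamma$ fixes either all the points of $I$ or none of them.
\end{lemma}

\begin{proof}
Assume the contrary. Replacing $\gamma$ by its inverse if necessary, we find $\xi\in I$ such that the points $\xi_k=\gamma^k\xi$, $k\in\Z$, are strictly monotone in $I$ and converge to some $\zeta\in I$ as $k\to+\infty$. The angle $\theta=\angle(\xi_k,\xi_{k+1})>0$ does not depend on $k$. Fix $j$ with $j\theta>\pi$. A path in the circle from $\xi_0$ to $\xi_j$ passes in order either through $\xi_1,\dots,\xi_j$ or through $\xi_{-1},\dots,\xi_{-j}$. Its length is therefore at least $j\theta$, and there is a geodesic $c$ of $X$ joining $\xi_0$ to $\xi_j$.

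Consider a sector with vertex $o$ and angle less than $\pi$, centered on the ray to $\zeta$. It is convex, being the intersection of two half-planes. For large $k$ it contains both ends of $\gamma^kc$, hence all of $\gamma^kc$. Since the angle is arbitrary and $\gamma^kc(0)$ leaves every compact set, $\gamma^kc(0)$ converges to $\zeta$. So $\zeta\in\Lambda$, a contradiction.
\end{proof}

\section{Proofs of the results}

\subsection{Closure of horospheres}

In this subsection, $M$ is any nonelementary rank $1$ manifold.

\begin{lemma}\label{lem_return}
Let $\gamma$ have rank $1$. Let $b_n\in\B$ satisfy $b_n(o)\to-\infty$, and assume that the centers of $b_n$ converge to a point different from $\gamma^-$. Then there are integers $k_n\to+\infty$ such that a subsequence of $\gamma^{k_n}b_n$ converges to $b^++t$ for some $t\in\R$.
\end{lemma}

\begin{proof}
For large $n$, the number $[b_n,b^-]$ is finite. It is at most $b_n(o)+b^-(o)$, so it tends to $-\infty$. Choose $k_n\to+\infty$ such that
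$$[\gamma^{k_n}b_n,b^-]=[b_n,b^-]+k_nl(\gamma)\in[0,l(\gamma)].$$
The centers of $\gamma^{k_n}b_n$ tend to $\gamma^+$ by Proposition \ref{prop_ballmann}, so we can write $\gamma^{k_n}b_n=b_n'+t_n$ with $b_n'\to b^+$. Since $[b_n',b^-]\to0$, the sequence $t_n$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_general}]
Let $\gamma\in\Gamma$ be a rank $1$ element that translates the geodesic of $\tilde v_0$ forward. Take $b^+=b_{\tilde v_0}$ and put $F=\overline{\Gamma b^+}$. By \eqref{eq_duality}, the set $\Omega_t$ corresponds to $F+t$.

\textit{Step 1. If $b$ is horospherical, then $\overline{\Gamma b}$ contains some $F+t$.} Choose $\alpha_n\in\Gamma$ such that $\alpha_nb(o)\to-\infty$ and the centers of $\alpha_nb$ converge. Multiplying all the $\alpha_n$ on the left by a fixed element, we can assume that the limit is not $\gamma^-$. By Lemma \ref{lem_return}, $\overline{\Gamma b}$ contains some $b^++t$, hence $F+t$.

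\textit{Step 2. If $b\in F$ is horospherical, then $\overline{\Gamma b}=F$.} The set $P=\{t:F+t\subset F\}$ is a closed subsemigroup of $\R$, and it contains $l(\gamma)\Z$ by \eqref{eq_shift}. A closed subsemigroup of the compact group $\R/l(\gamma)\Z$ is a subgroup. So $P$ is a group, and $F+t=F$ for $t\in P$. Step 1 gives $F+t\subset\overline{\Gamma b}\subset F$ for some $t$. Then $t\in P$, and the inclusions are equalities.

\textit{Step 3. The set of centers of the elements of $F$ is $\Lambda$, and $\Len\subset P$.} This set is a nonempty invariant subset of $\Lambda$. It is closed, being the image of the compact set $\{b\in F:0\le b(o)\le l(\gamma)\}$. By minimality it is $\Lambda$. In particular, the sets $\Omega_t$ cover $\Omega^+$. If $\alpha\in\Gamma$ has rank $1$, then $F$ contains a function $a$ with center $\alpha^+$. Since $\alpha a=a+l(\alpha)$, this function is horospherical, and $F=\overline{\Gamma a}$ is invariant under the addition of $l(\alpha)$.

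\textit{Step 4. If $b$ and $b+t$ belong to $F$, then $t\in\Len$.} After applying an element of $\Gamma$, we can assume that the center of $b$ is not $\gamma^-$. By Lemma \ref{lem_lengths} and continuity, both $[b,b^-]$ and $[b+t,b^-]$ are in $\Len$. Their difference is $t$.

\textit{Conclusion.} Steps 3 and 4 give the assertions on the sets $\Omega_t$. Item 1 follows from Steps 1 and 2 and Lemma \ref{lem_minimizing}. For item 2, assume that $\overline{H(v)}$ contains a nonempty open subset of $\Omega_t$. Then it meets $H(g_tv_0)$, so $b^++t\in\overline{\Gamma b_{\tilde v}}$. By \eqref{eq_shift}, the function $b\mapsto b(o)$ is not bounded below on $\overline{\Gamma b_{\tilde v}}$. Hence $b_{\tilde v}$ is horospherical, and the ray is not almost minimizing.
\end{proof}

\subsection{Closure of horocyclic orbits}

In this subsection and the next one, $M$ is a surface as in Theorem \ref{thm_surfaces}. By Proposition \ref{prop_nonarith}, $\Omega_t=\Omega^+$ for all $t$.

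\begin{lemma}\label{lem_escape}
Assume that $v_n\to v$ and $h_{s_n}v_n\to w$ in $T^1M$, where $|s_n|\to\infty$ and $v,w\notin\Omega^+$. Then $v$ is $h_s$-periodic.
\end{lemma}

\begin{proof}
Choose lifts and $\gamma_n\in\Gamma$ such that $\tilde v_n\to\tilde v$ and $\gamma_nh_{s_n}\tilde v_n\to\tilde w$. The flow is proper on $T^1X$, so $\gamma_n$ leaves every finite set. Let $I$ be the component of $\partial X\setminus\Lambda$ that contains $\tilde v_+$. For large $n$, $\gamma_nI$ is the component that contains $\tilde w_+$. After changing the lift of $w$, we can assume that $\gamma_nI=I$.

Since $\Lambda\ne\partial X$, the surface is not compact and $\Gamma$ is free. The stabilizer of $I$ fixes the end points of $I$, so by Lemma \ref{lem_stabilizer} it is generated by one element $\gamma$. Thus $\gamma_n=\gamma^{k_n}$ with $|k_n|\to\infty$. If $\gamma$ had no fixed point in $I$, the points $\gamma^{k_n}(\tilde v_n)_+$ would leave every compact subset of $I$, whereas they converge to $\tilde w_+\in I$. By Lemma \ref{lem_gap}, $\gamma$ fixes every point of $I$.

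We can now write $\gamma b_{\tilde v_n}=b_{\tilde v_n}+\chi_n$ and $\gamma b_{\tilde v}=b_{\tilde v}+\chi$, with $\chi_n\to\chi$. The functions $\gamma_nb_{\tilde v_n}=b_{\tilde v_n}+k_n\chi_n$ converge to $b_{\tilde w}$, so $k_n\chi_n$ is bounded and $\chi=0$. Hence $\gamma$ preserves the horocycle of $\tilde v$.
\end{proof}

The set $\Omega^+$ is closed and invariant, so the lemma with $v_n=v$ gives
\begin{equation}\label{eq_omega}
\omega_+(v)\cup\omega_-(v)\subset\Omega^+\quad\text{whenever $v$ is not $h_s$-periodic.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_surfaces}]
By \eqref{eq_omega}, $\overline{h_\R v}\subset h_\R v\cup\Omega^+$ for every $v$. Items 1 and 2 now follow from Theorem \ref{thm_general}.

Put $b=b_{\tilde v}$. The horoball of $b'\in\B$ meets the closed ball of center $o$ and radius $R$ if and only if $b'(o)\le R$. If all the sets $\{b'\in\Gamma b:b'(o)\le R\}$ are finite, then $\Gamma b$ is closed, and so is $h_\R v$. Conversely, assume that $\Gamma b$ is closed. It is countable, so it cannot contain all the functions centered in $\Lambda$, and $b$ is not horospherical. The above sets are therefore compact. By Baire's theorem $\Gamma b$ has an isolated point, so it is discrete and these sets are finite.
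\end{proof}

\begin{remark}\label{rem_finite}
Assume that $\Gamma$ is finitely generated. A ray that converges to no end returns to a compact set at arbitrarily large times, so it is not almost minimizing and it lies in $\Omega^+$. Now take a ray that converges to an exceptional parabolic or cylindrical end and is not eventually minimizing. By the description of these ends in \cite[Section 2]{Bur23}, the isometry of the end fixes the end point of a lift of the ray, but does not preserve the horocycles centered there. It adds a nonzero constant to the Busemann function, so this ray is not almost minimizing either. This recovers items 2 and 4 of \cite[Theorem 1.1]{Bur23}. The two other items of that theorem concern the closed horocycles.
\end{remark}

\subsection{Half-horocycles and nonwandering set}

\begin{proof}[Proof of Theorem \ref{thm_half}]
By symmetry, we only treat $\omega_+$. Write $b=b_{\tilde v}$, $c=c_{\tilde v}$ and $\xi=\tilde v_+$. Another geodesic pointing to $\xi$ does not cross $c$.

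Assume that $\omega_+(v)=\Omega^+$. Let $\tilde w$ be a vector at $o$ that points to $\Lambda$, and fix $T>0$. There are $s_n\to+\infty$ and $\gamma_n\in\Gamma$ such that $\gamma_nh_{s_n}\tilde v\to g_{-T}\tilde w$. The points $x_n=\pi(g_Th_{s_n}\tilde v)$ lie in $X^+_{\tilde v}$, leave every compact set, and satisfy $b(x_n)=-T$. Since $b$ is proper on each bounded neighborhood of $c$, we have $d(x_n,c)\to+\infty$. Moreover, $d(x_n,\gamma_n^{-1}o)\to0$. As $T$ is arbitrary, $v$ is positively horocyclic.

Conversely, let $y_n=\alpha_n^{-1}o$ be as in the definition. We can assume that $\alpha_n\xi$ converges, and we choose a rank $1$ element $\gamma\in\Gamma$ such that $\gamma^-$ is not the limit. By Lemma \ref{lem_return}, along a subsequence $\gamma^{k_n}\alpha_nb\to b^++t$ with $k_n\to+\infty$. Put $z_n=\alpha_n^{-1}\gamma^{-k_n}o$. The numbers $b(z_n)$ are bounded.

By Proposition \ref{prop_ballmann}, for large $n$ there are geodesics $c_n$ from $\gamma^-$ to $\alpha_n\xi$ with $c_n(0)$ bounded. Their negative rays are asymptotic to an axis of $\gamma$. By convexity, there is a constant $C$ such that $d(c_n(-kl(\gamma)),\gamma^{-k}o)\le C$ for all $k\ge0$. The geodesic $\sigma_n=\alpha_n^{-1}c_n$ points to $\xi$, and it passes within $C$ of $y_n$ at time $0$ and within $C$ of $z_n$ at time $-k_nl(\gamma)$. The distance from $\sigma_n$ to $c$ is convex and bounded in the future, hence nonincreasing. It follows that $\sigma_n$ lies in $X^+_{\tilde v}$ for large $n$, and that $d(z_n,c)\to+\infty$.

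Let $h_{s_n}\tilde v$ be the vector of $H(\tilde v)$ tangent to $\sigma_n$. Its base point is at bounded distance from $z_n$, because $b(z_n)$ is bounded. Hence $s_n\to+\infty$, and a subsequence of $\gamma^{k_n}\alpha_nh_{s_n}\tilde v$ converges to a vector $\tilde w$ with $b_{\tilde w}=b^++t$. So $\omega_+(v)$ contains a vector $w$ whose orbit is dense in $\Omega^+$. Since $\omega_+(v)$ is closed and invariant under the whole flow, it contains $\Omega^+$. In particular $v$ is not periodic, and \eqref{eq_omega} gives the equality.

Next, assume only that $g_{\R_+}v$ is not almost minimizing. Since $\Gamma b$ is countable, some $g_tv_0$ is not in $h_\R v$. By Theorem \ref{thm_surfaces}, this vector is in $\omega_+(v)$ or $\omega_-(v)$, and that set is then equal to $\Omega^+$ as above. This also shows that the vectors of $\Omega^+$ are nonwandering. Periodic vectors are clearly nonwandering. Finally, a nonwandering vector outside $\Omega^+$ is periodic, by Lemma \ref{lem_escape} with $w=v$.
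\end{proof}

\subsection{A manifold with arithmetic length spectrum}

This subsection is independent of the previous ones until the proof of Corollary \ref{cor_example}. We perturb the metric of $\HH^3$ near the sides of two ideal triangles, and then we place copies of these triangles along a tree. We will use repeatedly that the gradient lines of a function with gradient of norm one are unit speed geodesics.

\subsubsection{Two ideal triangles}

Let $\HH^3=\{(x,y,z):z>0\}$, with metric $m_0=z^{-2}(dx^2+dy^2+dz^2)$ and boundary $\mathbb C\cup\{\infty\}$. Put
$$p=\frac{y}{y^2+z^2},\qquad u=\log\frac{y^2+z^2}{z}.$$
The inversion $(y,z)\mapsto(p,e^{-u})$ is an isometry of the hyperbolic half-plane, and $1/z=e^{-u}+p^2e^u$. So $(x,p,u)$ are global coordinates in which
\begin{equation}\label{eq_metric}
m_0=du^2+e^{2u}dp^2+(e^{-u}+p^2e^u)^2dx^2.
\end{equation}
The $u$-curve with parameters $(x,p)$ is the geodesic from $x$ to $x+i/p$. The dilation $D$ of ratio $e^L$ centered at the origin acts by
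\begin{equation}\label{eq_dilation}
D(x,p,u)=(e^Lx,e^{-L}p,u+L).
\end{equation}

We consider two \emph{models}. Each consists of an ideal triangle $T$, a vertex $\xi$ of $T$, and coordinates $(a,q,f)$ on $\HH^3$:
\begin{itemize}
\item in model 1, $T$ has vertices $\xi=\infty$, $1$, $-1$, and $(a,q,f)=(x,p,-u)$,
\item in model 2, $T$ has vertices $\xi=0$, $i$, $-i$, and $(a,q,f)=(p,x,u)$.
\end{itemize}
In both models, $|df|=1$ and the plane of $T$ is $\{q=0\}$. The two sides of $T$ issuing from $\xi$ are the $f$-curves $(a,q)=(\pm1,0)$. By \eqref{eq_metric}, along these sides the Hessian of $f$ on the normal plane is diagonal in the orthogonal basis $(\partial_a,\partial_q)$, with eigenvalues $1$ and $\kappa(f)$. Here $\kappa=-1$ in model 1 and $\kappa=\tanh$ in model 2.

Let $\sigma(t)$ be the side $(a,q,f)=(1,0,t)$. Let $\rho$ be the rotation of order three that preserves $T$ and sends $\xi$ to $\sigma(+\infty)$, and put $(a',q',f')=(a,q,f)\circ\rho^{-1}$. The geodesic $\rho^{-1}\sigma$ is the other side issuing from $\xi$, run backwards. So there is a constant $\tau$ such that $(a',q',f')=(-1,0,\tau-t)$ at $\sigma(t)$.

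\subsubsection{Perturbation along the sides}

The next lemma connects the gradient lines of $f$ to those of $-f'$ by segments of constant length. The perturbation is supported in thin tubes around geodesic segments, as in the work of Klingenberg and Takens \cite{KT72}. All $C^2$ norms are taken with respect to $m_0$.

\begin{lemma}\label{lem_vertex}
Let $0<\varepsilon'<1$. In each model, there exist a smooth $\rho$-invariant function $\psi$, a compact $\rho$-invariant set $K$, positive constants $S,\lambda,r$, and a continuous map $\Phi:[-r,r]^2\to[-2,2]^2$ with the following properties.
\begin{enumerate}
\item We have $\|\psi\|_{C^2}<\varepsilon'$ and $\supp\psi\subset K\cap\{f>-S\}$.
\item If $(a_1,a_2)=\Phi(q_1,q_2)$, then $K$ contains a geodesic segment of the metric $(1+\psi)m_0$, of length $\lambda$, which starts at the point $(a,q,f)=(a_1,q_1,-S)$ with velocity $\nabla f$, and ends at the point $(a',q',f')=(a_2,q_2,-S)$ with velocity $-\nabla f'$.
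\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_1,E_2$ be parallel unit normal fields along $\sigma$, with $E_1$ tangent to the plane of $T$ and $E_2$ orthogonal to it. We use the Fermi coordinates $(t,\zeta)\mapsto\exp_{\sigma(t)}(\zeta_1E_1+\zeta_2E_2)$. In these coordinates, $m_0$ is the sum of $\cosh^2|\zeta|\,dt^2$ and the metric of $\HH^2$ in normal coordinates $\zeta$. The symbol $O(|\zeta|^k)$ denotes a smooth function that vanishes to order $k$ along $\sigma$.

\textit{Step 1. Interpolation between $f$ and $-f'$.} The functions $w_-=f$ and $w_+=\tau-f'$ are equal to $t$ on $\sigma$, and their gradient there is $\dot\sigma$. Hence
$$w_\pm=t+\tfrac12\langle U_\pm(t)\zeta,\zeta\rangle+R_\pm,\qquad R_\pm=O(|\zeta|^3),$$
where $U_-(t)=\diag(1,\kappa(t))$ and $U_+(t)=\diag(-1,-\kappa(\tau-t))$. Put $J=\diag(1,-1)$. As $t\to-\infty$ we have $U_-\to J$ and $\dot U_-\to0$. As $t\to+\infty$ we have $U_+\to-J$ and $\dot U_+\to0$.

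Conjugating $J$ by rotations of angle going from $0$ to $\pi/2$, we get a smooth path $V$ of symmetric matrices such that $V^2=\Id$, $V=J$ on $(-\infty,-1/2]$ and $V=-J$ on $[1/2,+\infty)$. Let $\theta$ be a smooth function equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,+\infty)$. For $N>0$, define
\begin{align*}
U(t)&=V(t/N)+\theta(-t/N)\,(U_-(t)-J)+\theta(t/N)\,(U_+(t)+J),\\
w&=t+\tfrac12\langle U(t)\zeta,\zeta\rangle+\theta(-t/N)R_-+\theta(t/N)R_+.
\end{align*}
Then $w=w_-$ for $t\le-N$ and $w=w_+$ for $t\ge N$. The matrix
$$A(t)=\dot U(t)+U(t)^2-\Id$$
tends to $0$ as $N\to\infty$, uniformly in $t$. The function $E=|dw|^2-1$ vanishes for $|t|\ge N$, and
\begin{align*}
E&=(1-|\zeta|^2)\big(1+\tfrac12\langle\dot U\zeta,\zeta\rangle\big)^2+|U\zeta|^2-1+O(|\zeta|^3)\\
&=\langle A(t)\zeta,\zeta\rangle+O(|\zeta|^3).
\end{align*}

\textit{Step 2. The metric.} Fix a smooth function $\chi$ on $\R^2$, supported in the unit disc and equal to $1$ near the origin. Put $\psi_0=\chi(\zeta/\delta)E$. It is supported in $\{|t|\le N,\ |\zeta|\le\delta\}$. In estimating its derivatives, each differentiation in $\zeta$ costs one power of $\delta$, and a differentiation in $t$ costs none. The Christoffel symbols are bounded for $|\zeta|\le1$, uniformly in $t$. Therefore, for $\delta\le 1$,
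$$\|\psi_0\|_{C^2}\le C\sup_t\|A(t)\|+C_N\delta,$$
where $C$ depends only on $\chi$ and $C_N$ does not depend on $\delta$. We first choose $N$ such that $\sup\|A\|\le1$ and $C\sup\|A\|<\varepsilon'/2$. We then choose $\delta$ such that $C_N\delta<\varepsilon'/2$, and such that $\supp\psi_0$ is disjoint from its images under $\rho^{\pm1}$ and from the two other sides of $T$. This is possible because the three sides are disjoint closed subsets of $\HH^3$.

Put $\psi=\psi_0+\psi_0\circ\rho+\psi_0\circ\rho^2$ and $m=(1+\psi)m_0$. We have $\|\psi\|_{C^2}<\varepsilon'$. In a neighborhood of $\sigma$, $\psi$ is equal to $E$, so $m=|dw|^2m_0$ and $|dw|_m=1$. In this neighborhood, the integral curves of the $m$-gradient $Z$ of $w$ are unit speed geodesics of $m$, along which $w$ increases at unit speed. Moreover,
\begin{equation}\label{eq_field}
Z=\partial_t+(U(t)\zeta)\cdot\partial_\zeta+O(|\zeta|^2).
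\end{equation}
In particular, $\sigma$ is one of these curves.

\textit{Step 3. The transition map.} Choose $S>N+|\tau|$ such that $\supp\psi\subset\{f>-S\}$. By invariance, we also have $\supp\psi\subset\{f'>-S\}$. Near $\sigma(-S)$, the field $Z$ is $\nabla f$. Near $\sigma(S+\tau)$, it is $-\nabla f'$. Its flow at time $\lambda=2S+\tau$ sends a neighborhood of $\sigma(-S)$ in $\{f=-S\}$ to a neighborhood of $\sigma(S+\tau)$ in $\{f'=-S\}$. This defines a local diffeomorphism $(a,q)\mapsto(a',q')$, which sends $(1,0)$ to $(-1,0)$.

We claim that $\partial q'/\partial a\ne0$ at $(1,0)$. By \eqref{eq_field}, the image of $\partial_a$ under the linearized flow is a normal field $Y(t)$ along $\sigma$ that satisfies $\dot Y=UY$, and $Y(-S)$ is a nonzero multiple of $E_1$. The function $\varphi=|Y|^2$ satisfies
$$\dot\varphi=2\langle UY,Y\rangle,\qquad\ddot\varphi=2\langle(A+\Id)Y,Y\rangle+2|UY|^2\ge0.$$
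Since $U_-E_1=E_1$, we have $\dot\varphi(-S)>0$, and hence $\dot\varphi(S+\tau)>0$. If $\partial q'/\partial a$ vanished, $Y(S+\tau)$ would be a multiple of $E_1$. Since $U_+E_1=-E_1$, this would give $\dot\varphi(S+\tau)\le0$. The claim follows.

By the implicit function theorem, for $(q_1,q_2)$ in a small square $[-r,r]^2$ there are $a_1$ near $1$ and $a_2$ near $-1$, depending continuously on $(q_1,q_2)$, such that the transition map sends $(a_1,q_1)$ to $(a_2,q_2)$. This defines $\Phi$. We take for $K$ a compact $\rho$-invariant set that contains $\supp\psi$ and the corresponding integral curves of $Z$.
\end{proof}

\subsubsection{Gluing along a tree}

\begin{proof}[Proof of Theorem \ref{thm_example}]
We can assume that $\varepsilon<1$, and we begin with $n=3$. Apply Lemma \ref{lem_vertex} to both models, and write $\rho_i,\psi_i,K_i,S_i,\lambda_i,r_i$ for the objects of model $i$. They do not depend on the parameter $L$ of the dilation $D$, which we now take large. In particular, we require $L>S_1+S_2$ and $2e^{-L}\le\min(r_1,r_2)$.

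\textit{Step 1. The group.} Let $W$ be the hemisphere of Euclidean radius $e^{L/2}$ centered at the origin. It bounds an outer open half-space $P_\infty$ and an inner one $P_0$. As $L\to\infty$, the half-space $P_\infty$ shrinks to the point $\infty$, and $D^{-1}P_0$ shrinks to the point $0$. So, for large $L$, the three half-spaces $\rho_1^jP_\infty$ have pairwise disjoint closures in $\overline{\HH^3}$, and these closures miss $K_1$. The same holds for the half-spaces $\rho_2^jD^{-1}P_0$ and $K_2$. Put $\hat\rho_2=D\rho_2D^{-1}$ and
$$Q_1=\HH^3\setminus\bigcup_j\rho_1^jP_\infty,\qquad Q_2=\HH^3\setminus\bigcup_j\hat\rho_2^{\,j}P_0.$$
These two sets meet along $W$. Their union is convex, since it is the complement of four open half-spaces.

By Klein's combination theorem \cite[Chapter VII]{Mas88}, the group $G=\langle\rho_1,\hat\rho_2\rangle$ is discrete and is the free product of its two cyclic factors. The translates of $Q_1$ and $Q_2$, which we call \emph{chambers}, tile $\HH^3$. They meet along the translates of $W$, which we call \emph{walls}. The dual graph of the tiling is the trivalent Bass--Serre tree $\mathcal T$ of $G$, and $G$ acts simply transitively on its edges. The distance between distinct walls has a positive lower bound, so the orbit maps of $G$ in $\HH^3$ are quasi-isometric embeddings.

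Let $\Gamma$ be the kernel of the homomorphism $G\to\Z/3\Z$ that sends both generators to $1$. It acts freely on $\mathcal T$, and $\mathcal T/\Gamma$ consists of two vertices joined by three edges. So $\Gamma$ is a convex cocompact free group of rank two.

\textit{Step 2. The metric.} Let $\Psi$ be the $G$-invariant function equal to $\psi_1$ on $Q_1$ and to $\psi_2\circ D^{-1}$ on $Q_2$. It is smooth, because it vanishes near the walls, and $\|\Psi\|_{C^2}<\varepsilon'$. Put $m=(1+\Psi)m_0=e^{2\phi}m_0$. The curvature of $m$ on a plane with $m_0$-orthonormal basis $(Y_1,Y_2)$ is
$$e^{-2\phi}\Big(-1-|\nabla\phi|^2+\sum_{i=1,2}\big(d\phi(Y_i)^2-\nabla^2\phi(Y_i,Y_i)\big)\Big).$$
It lies in $[-1-\varepsilon,-1+\varepsilon]$ if $\varepsilon'$ was chosen small enough in terms of $\varepsilon$. The metric $m$ is bi-Lipschitz to $m_0$, so $M=(\HH^3,m)/\Gamma$ is complete and convex cocompact.

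\textit{Step 3. Coordinates at the walls.} To each pair formed by a chamber and one of its walls, we attach coordinates $(a,q,f)$ on $\HH^3$. For $(Q_1,W)$ we take those of model 1. For $(Q_2,W)$ we take those of model 2 composed with $D^{-1}$. We transport them to the other pairs by $G$. By \eqref{eq_dilation}, the two systems $(a,q,f)$ and $(\bar a,\bar q,\bar f)$ attached to the two sides of a wall are related by
\begin{equation}\label{eq_wall}
q=e^{-L}\bar a,\qquad\bar q=e^{-L}a,\qquad f+\bar f=-L.
\end{equation}
The systems attached to two walls of the same chamber differ by the rotation of that chamber or by its inverse. So Lemma \ref{lem_vertex} applies to each ordered pair of distinct walls of a chamber. For one of the two orders, we reverse the segments, and we exchange the two variables and the two components of $\Phi$. The segments lie in the interior of the chamber, so they are geodesics of $m$.

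\textit{Step 4. The closed geodesics.} Let $\gamma\in\Gamma$ be nontrivial. It translates a line of $\mathcal T$ by an even number $k$ of edges. Let $C_j$, $j\in\Z$, be the successive chambers along this line, so that $\gamma C_j=C_{j+k}$. Let $\Phi_j$ be the map given by Lemma \ref{lem_vertex} for the walls through which the line enters and leaves $C_j$. We have $\Phi_{j+k}=\Phi_j$.

The $k$-periodic sequences $(a_j,a_j')_{j\in\Z}$ in $[-2,2]^2$ form a cube of dimension $2k$. The map
$$(a_j,a_j')_j\longmapsto\big(\Phi_j(e^{-L}a_{j-1}',\,e^{-L}a_{j+1})\big)_j$$
sends this cube continuously to itself. By Brouwer's theorem it has a fixed point, which we still denote by $(a_j,a_j')_j$. Let $c_j\subset C_j$ be the corresponding segment of Lemma \ref{lem_vertex}. Then $\gamma c_j=c_{j+k}$.

Let $(a,q,f)$ and $(\bar a,\bar q,\bar f)$ be the systems attached to the common wall of $C_j$ and $C_{j+1}$, on the side of $C_j$ and of $C_{j+1}$ respectively. Let $S$ and $\bar S$ be the constants of these two chambers. The segment $c_j$ ends at $(a,q,f)=(a_j',e^{-L}a_{j+1},-S)$ with velocity $-\nabla f$. By \eqref{eq_wall}, this means that it ends at
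$$(\bar a,\bar q,\bar f)=(a_{j+1},\,e^{-L}a_j',\,S-L)$$
with velocity $\nabla\bar f$. The segment $c_{j+1}$ starts at
$$(\bar a,\bar q,\bar f)=(a_{j+1},\,e^{-L}a_j',\,-\bar S)$$
with velocity $\nabla\bar f$. So a piece of an $\bar f$-curve, of length $L-S_1-S_2$, leads from the end of $c_j$ to the start of $c_{j+1}$, with matching velocities. This piece is a hyperbolic geodesic, so it stays in the convex set $C_j\cup C_{j+1}$. On it we have $f\le-S$ and $\bar f\le-\bar S$. By item 1 of Lemma \ref{lem_vertex}, it avoids $\supp\Psi$, and hence it is also a geodesic of $m$.

The segments $c_j$ and the connecting pieces thus form a complete geodesic of $m$. The element $\gamma$ translates it by $k\ell$, where
$$\ell=L-S_1-S_2+\tfrac12(\lambda_1+\lambda_2).$$
We choose $L$ such that $\ell$ is an integer. In negative curvature, a free homotopy class contains at most one closed geodesic. So we have found all the closed geodesics of $M$, and their lengths are those of the corresponding loops in the graph $\mathcal T/\Gamma$ with edges of length $\ell$.

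\textit{Step 5. Higher dimensions.} Given an example $(M,m)$, consider the complete metric $ds^2+\cosh^2(s)\,m$ on $\R\times M$. By the curvature formula for warped products, each of its sectional curvatures has the form $-1+\mu(K_M+1)/\cosh^2s$, where $\mu\in[0,1]$ and $K_M$ is a sectional curvature of $M$. So the curvature bounds are preserved. The hypersurface $\{0\}\times M$ is totally geodesic and is a deformation retract. The new manifold is therefore convex cocompact and has the same closed geodesics. We conclude by induction on $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_example}]
Since $M$ is convex cocompact, each ray $g_{\R_+}v$ with $v\in\Omega^+$ stays in a compact set, so it is not almost minimizing. By Theorem \ref{thm_example}, $\Len=2\ell\Z$. By Theorem \ref{thm_general}, the closures of the horospheres of $\Omega^+$ are exactly the pairwise disjoint sets $\Omega_t$, $t\in\R/2\ell\Z$. The last assertion follows from the equivalence of Dal'bo \cite{Dal00} recalled in the introduction.
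\end{proof}

\end{document}
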